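# The biharmonic Green function of an arbitrary domain in ℝ⁸

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Dirichlet Green function of Δ² in any bounded open subset of ℝ⁸ is dominated in absolute value by the fundamental solution. This settles the only remaining case of Maz'ya's problems on domain-independent bounds for polyharmonic Green functions and on the boundedness of variational solutions.

## 1. Known results and new results

Let $G_\Omega$ be the Dirichlet Green function of $(-\Delta)^m$ in a bounded open set $\Omega\subset\mathbb R^n$. Mayboroda and Maz'ya [1, 2] estimated $G_\Omega$ and its regular part, with constants independent of $\Omega$, for $2\le n\le 2m+1$. When $n>2m$, the basic estimate is

$$|G_\Omega(P,Q)|\le C(m,n)\,|P-Q|^{2m-n}.\tag{1.1}$$

It is classical for $m=1$. For $m\ge2$ the following was known.

* Maz'ya [3, 4] proved (1.1) for $m=2$, $5\le n\le7$, and for $m\ge3$, $n\in\{2m+1,2m+2\}$. Problems 32–34 of [5] ask whether (1.1), the boundedness of solutions, and his bounds for capacitary potentials persist in higher dimensions.
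* Li [6] recently disproved all three for $m=2$, $n\ge9$, and for $m\ge3$, $n\ge2m+3$.

This leaves exactly $(m,n)=(2,8)$. There the weighted positivity used in [3, 4] fails, and even the boundedness of solutions with smooth data was open.

From now on $m=2$ and $n=8$. Let $\Gamma(P)=(16\pi^4)^{-1}|P|^{-4}$ be the fundamental solution and let $d(P)=\operatorname{dist}(P,\partial\Omega)$.

**Theorem A.** *For every bounded open $\Omega\subset\mathbb R^8$ and all distinct $P,Q\in\Omega$,*

$$|G_\Omega(P,Q)|\le\Gamma(P-Q),\qquad 0\le\Gamma(P-Q)-G_\Omega(P,Q)\le\frac{C}{\max\{d(P),d(Q),|P-Q|\}^4},$$

*where $C$ is absolute. In particular, the solution $u\in H_0^2(\Omega)$ of $\Delta^2u=f\in L^p(\Omega)$, $p>2$, satisfies $|u|\le\Gamma*|f|$ and is bounded. The biharmonic capacitary potential of every compact $K\subset\mathbb R^8$ satisfies $0\le U_K\le2$ off $K$.*

The constant 1 in the first inequality is optimal, as one sees by letting $P\to Q$. Combined with [3, 4, 6], the theorem completes the classification.

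**Corollary.** *For $n>2m$, estimate (1.1) holds for all bounded open sets if and only if $m=1$, or $n\le2m+2$, or $m=2$ and $n\le8$.*

There is also a local result. Call $u\in H^2_{loc}(B)$ a *local solution* in a ball $B$ if $\Delta^2u=0$ in $\Omega\cap B$ and $\chi u\in H_0^2(\Omega\cap B)$ for all $\chi\in C_c^\infty(B)$.

**Theorem B.** *For every open $\Omega\subset\mathbb R^8$, local solutions in a ball $B_r$ satisfy*

$$\|u\|^2_{L^\infty(B_{r/2})}\le Cr^{-8}\int_{B_r}u^2,$$

*with $C$ absolute. If $\Omega$ is a bounded Lipschitz domain, there are $C,\alpha>0$ such that local solutions in small balls $B_{r_0}$ centred on $\partial\Omega$ satisfy*

$$\int_{B_r}|\nabla u|^2\le C(r/r_0)^{6+2\alpha}\int_{B_{r_0}}|\nabla u|^2,\qquad 0<r<r_0.\tag{1.2}$$

Section 6 records a consequence for the $L^p$ Dirichlet problem.

**Method.** As in [2, 3], we use logarithmic coordinates and spherical harmonics, and test the equation with multiples of $u$. The obstacle is the function

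$$u_*=|P|^2-1\quad(|P|\le1),\qquad u_*=1-2|P|^{-4}+|P|^{-6}\quad(|P|\ge1).$$

Li's perforated-sphere construction [6] produces it as a limit of solutions. It passes from $1$ at infinity to $-1$ at the origin, so our estimates must lose nothing on it. We cut the radial axis into intervals on which the spherical mean of $u$ is monotone, and use weights that depend on this mean.

## 2. Differential inequalities on spheres

Let $B$ be a ball centred at $0$, or $\mathbb R^8$. Call a real $u\in H^2_{loc}(B)$ *admissible* if

$$\int\Delta u\,\Delta(\chi u)=0\qquad\text{for all }\chi\in C_c^\infty(B).$$

Local solutions are admissible. Throughout Sections 2–5, $u$ is admissible.

Put $|P|=e^{-t/2}$ and regard $u(t)$ as an element of $L^2(S^7)$, with normalized measure, norm $|\cdot|$ and inner product $\langle\cdot,\cdot\rangle$. The operator $\Lambda=-\frac14\Delta_{S^7}$ vanishes on constants, and its other eigenvalues are at least $\frac74$. We have $\Delta^2=16e^{2t}L$, where

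$$L=\partial_t^4-4\partial_t^3+(1-2\Lambda)\partial_t^2+(6+4\Lambda)\partial_t+\Lambda(\Lambda+2).$$

By Hardy's inequality, $u,u',u'',\Lambda^{1/2}u',\Lambda u$ are square integrable near $+\infty$ with weight $e^{-2t}$. Define, in the sense of distributions,

$$\Psi=\langle u,u''\rangle-|u'|^2,\qquad \Phi=\Psi'-4\Psi-2|u'|^2+\langle(1-2\Lambda)u,u'\rangle+\langle(3+2\Lambda)u,u\rangle.\tag{2.1}$$

Then

$$\Phi'+|u''|^2+\langle(2\Lambda-1)u',u'\rangle+\langle\Lambda(\Lambda+2)u,u\rangle=0.\tag{2.2}$$

Indeed, for smooth $u$ the left side equals $\langle u,Lu\rangle$. After integration against a test function of $t$, this identity extends to $H^2_{loc}$ by density, and admissibility gives (2.2). Consequently $\Phi$, and then $\Psi$, have locally absolutely continuous representatives. We use these, and differential inequalities are understood almost everywhere.

Write $u=x+y$, where $x(t)\in\mathbb R$ is the spherical mean. Set

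$$p=x',\qquad z=x+p,\qquad g=z',\qquad I(t_0,t_1)=\int_{t_0}^{t_1}|y|^2dt,$$

and

$$\begin{aligned}
S&=\langle(\Lambda-\tfrac74)y,y\rangle\ge0,& Y&=|y''|^2+\tfrac52|y'|^2+\tfrac{13}2|y|^2+\tfrac{11}2S,\\
Z&=\langle y,y''\rangle-|y'|^2+\langle y,y'\rangle,& R&=4|y'|^2-\tfrac52\langle y,y'\rangle-\tfrac{13}2|y|^2.
\end{aligned}$$

By (2.2),

$$\Phi'\le p^2-p'^2-Y-\tfrac1{16}|y|^2=2pg-g^2-Y-\tfrac1{16}|y|^2.\tag{2.3}$$

The term $+p^2$ is the reason weighted positivity fails in dimension eight.

The function $H=\Psi+\langle u,u'\rangle+p^2-S$ is locally absolutely continuous. By (2.1),

$$H=xg+Z-S,\qquad H'=\Phi-3z^2+(5x+2p)g+5Z+R-2S.\tag{2.4}$$

We will use the algebraic inequality

$$\mu(Z-S)+\theta(5Z+R-2S)\le Y\qquad(0\le\theta\le1,\ -2\le\mu\le2-\theta).\tag{2.5}$$

To check it, note that the coefficient of $S$ in the right side minus the left side is positive. With $c=\mu+5\theta$, the rest of that difference is

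$$|y''-\tfrac c2y|^2+(\tfrac52+c-4\theta)|y'|^2+(\tfrac52\theta-c)\langle y,y'\rangle+(\tfrac{13}2(1+\theta)-\tfrac{c^2}4)|y|^2.$$

As (2.5) is affine in $(\theta,\mu)$, it suffices to consider the vertices $(0,-2),(0,2),(1,-2),(1,1)$. There the last three coefficients are $(\frac12,2,\frac{11}2)$, $(\frac92,-2,\frac{11}2)$, $(\frac32,-\frac12,\frac{43}4)$, $(\frac92,-\frac72,4)$. Each gives a positive form.

**Lemma 1.** *We have*

$$\Phi+2H\ge3z^2,\qquad H'\ge3H+2pg,\qquad H\le p^2.$$

*In particular, $\Phi\ge p^2+6xp+3x^2$.*

*Proof.* Let $E_0=2|y'|^2+\frac{15}2\langle y,y'\rangle+\frac{19}2|y|^2\ge0$ and $E=\Phi+2H-3z^2-E_0$. Substituting (2.3) and (2.4) gives

$$E'-2E\le-g^2-|y''+2y'+\tfrac34y|^2.$$

So $e^{-2t}E$ is nonincreasing. It differs from $(e^{-2t}\Psi)'$ by a function integrable near $+\infty$. If it were negative somewhere, $e^{-2t}\Psi$ would tend to $-\infty$, contradicting its integrability. Hence $E\ge0$, which proves the first inequality.

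Inserting $E\ge0$ in (2.4) gives $H'\ge3H+2pg+3S+E_0+R$. Since

$$E_0+R=6|y'|^2+5\langle y,y'\rangle+3|y|^2\ge0,$$

the second inequality follows. It implies $(H-p^2)'\ge3(H-p^2)$. As $e^{-2t}(H-p^2)$ is integrable near $+\infty$, we get $H\le p^2$. ∎

Call $t$ *critical* if $p(t)=0$. Call $\pm\infty$ critical if $p\to0$ and $x,\Phi$ have finite limits there. At every critical point, $\Phi\ge3x^2$.

## 3. Intervals on which the mean is monotone

Put $T=\log2<0.7$. The first lemma contains elementary versions of Nash's inequality.

**Lemma 2.** *Let $q\in H^1(a,b)$ be positive in $(a,b)$, with $q(a)=0$ and $\delta=\int_a^bq<\infty$. Infinite endpoints are allowed. Then $\mathcal N=\int_a^b(q^2-q'^2)$ satisfies:*

1. $\mathcal N\le\frac12\delta^2$;
2. $\mathcal N\le\frac3{14}\delta^2+q(b)^2$;
3. $\mathcal N\le-q(b)^2-\frac14\delta^2$ *if $b-a\le T$.*

*Proof.* Suppose first that $q(b)=0$. Use the variable $s=\int_a^tq$ and apply Wirtinger's inequality to $q^{3/2}$:

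$$\mathcal N=\int_0^\delta\Big(q-\tfrac49(\partial_sq^{3/2})^2\Big)ds\le\int_0^\delta\Big(q-\frac{4\pi^2}{9\delta^2}q^3\Big)ds\le\frac{\delta^2}{\sqrt3\,\pi}.$$

If $q(b)>0$, reflection at $b$ gives (1). Extending $q$ linearly to zero on $[b,b+1]$ gives

$$\mathcal N\le\frac{(\delta+q(b)/2)^2}{\sqrt3\,\pi}+\tfrac23q(b)^2.$$

By Cauchy–Schwarz, $(\delta+q(b)/2)^2\le\frac{65}{12}(\frac3{14}\delta^2+\frac13q(b)^2)$. Since $\frac{65}{12}<\sqrt3\pi$, this proves (2).

For (3), the quantities $q(b)^2$, $\int q^2$, $\delta^2$ are at most $T$, $T^2/2$, $T^3/3$ times $\int q'^2$, respectively, and $T+T^2/2+T^3/12<1$. ∎

**Lemma 3 (increasing mean).** *Suppose $x,p\ge0$ on $[t_0,t_1]$. Let $0\le\beta\le\frac14$ and $0\le v_0\le\frac23$. Then*

$$\big[\Phi+\beta z^2-\tfrac23p^2\big](t_1)+\tfrac1{16}I(t_0,t_1)\le\big[\Phi-v_0H+\beta z^2+\tfrac25\big((1-v_0)p+\beta z-x\big)_+^2\big](t_0).$$

*Proof.* Solve

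$$v'=\mu-3v,\qquad v(t_0)=v_0,\qquad \mu=2\min\Big\{1,\frac{((1-v)p+\beta z)_+}{x}\Big\},$$

with $\mu=2$ where $x=0$. A solution exists by Carathéodory's theorem, and $0\le\mu\le2$ forces $0\le v\le\frac23$. Put

$$k=1-v+\beta,\qquad\omega=(1-v)p+\beta z-x\le kp,\qquad N=\Phi-vH+\beta z^2+\tfrac25\omega_+^2.$$

We have $2(1-v)p+2\beta z-\mu x=2\omega_+$. Where $\omega>0$ we have $\mu=2$, so $\omega'=kg-4(1-v)p$. Also $-Y-\mu H\le-\mu xg$, by (2.5) with $\theta=0$. Thus (2.3) and Lemma 1 give

$$\begin{aligned}
N'+\tfrac1{16}|y|^2&\le-g^2+2\omega_+g+\tfrac45\omega_+\big(kg-4(1-v)p\big)\\
&\le p\,\omega_+\big[k(1+\tfrac25k)^2-\tfrac{16}5(1-v)\big].
\end{aligned}$$

The bracket is largest for $\beta=\frac14$. It is then convex in $v$ and negative at $v=0$ and $v=\frac23$. Integrate, and use $vH\le\frac23p^2$ at $t_1$. ∎

**Lemma 4 (decreasing mean).** *Let $a$ be critical, and suppose that $\frac37\le x\le1$ and $p\le0$ on $(a,t_1]$. If $\Phi(a)<3+\frac32(1-x(a))^2$, then*

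$$\big[\Phi-\tfrac{12}5(xp+z^2)\big](t_1)+\tfrac1{16}I(a,t_1)\le\tfrac{15}4.\tag{3.1}$$

*Proof.* Put

$$\xi=1-x,\qquad q=-p,\qquad w=4q-6\xi,\qquad D=6(\xi-q)-g,$$

$$V=\Phi-3+3(q-\xi)^2,\qquad K=H-6x(\xi-q)=-xD+Z-S.$$

Then $q'=D+5q-6\xi$, and (2.3), (2.4) become

$$V'\le-D(D+w)-Y-\tfrac1{16}|y|^2,\qquad K'=V+(x+2q)D+5Z+R-2S.$$

Let $\nu$ be the point of $[0,2x]$ nearest to $w$, and let $\omega=w-\nu$. We have $w'=4D+4w-2q$. Considering $\omega<0$ and $\omega>0$ separately, we obtain

$$(\omega^2/8)'\ge\omega D+\omega^2.$$

Solve, backwards from $\theta(t_1)=0$,

$$\theta'=\theta^2+\mu,\qquad\mu=\frac{\theta(x+3\xi+\nu/2)-\nu}{x}.$$

The function $\bar\theta=2x/(2x+3\xi)\le1$ is nonincreasing. We have $\mu\le0$ when $\theta=0$, and $\mu\ge0$ when $\theta=\bar\theta$. By comparison, the solution exists on $(a,t_1]$ and $0\le\theta\le\bar\theta$. It follows that $-2\le\mu\le2-\theta$, so (2.5) applies.

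Let $N=V-\omega^2/8+\theta K$. Using $2q=3\xi+\nu/2+\omega/2$ and (2.5), we find

$$N'-\theta N+\tfrac1{16}|y|^2\le-D^2-(2-\tfrac\theta2)\omega D-(1-\tfrac\theta8)\omega^2\le0.$$

As $t\downarrow a$, we have $K\le q^2+6xq\to0$ by Lemma 1, and

$$V-\omega^2/8\to\Phi(a)-3-\tfrac32\xi(a)^2<0.$$

So $N$ is negative near $a$. It therefore stays negative, and $N'\le-\frac1{16}|y|^2$. Hence, at $t_1$,

$$\Phi+\tfrac1{16}I(a,t_1)\le3-3(q-\xi)^2+\omega^2/8.$$

Put $k=q-x$, so that $w=4k+10x-6$. Let $\epsilon$ be $10x-6$ minus its nearest point in $[0,2x]$. Then $|\omega|\le|4k+\epsilon|$. Thus the right side of (3.1) minus the left side is at least

$$\tfrac{17}5k^2+(\tfrac{48}5x-6-\epsilon)k+\tfrac{48}5(x-\tfrac58)^2-\tfrac18\epsilon^2.$$

Its minimum over $k\in\mathbb R$ is as follows.

| range of $x$ | $\epsilon$ | minimum |
|---|---|---|
| $[\frac37,\frac35]$ | $10x-6$ | $-\frac{99}{34}x^2+3x-\frac34$ |
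| $[\frac35,\frac34]$ | $0$ | $\frac{48}{17}(x-\frac58)^2$ |
| $[\frac34,1]$ | $8x-6$ | $\frac{24}{17}x^2-\frac34$ |

The first expression is concave, with endpoint values $\frac3{3332}$ and $\frac3{1700}$. The other two are also nonnegative on their ranges. ∎

## 4. Crossing a zero of the mean

**Lemma 5.** *Suppose, after a translation in $t$, that $u$ is defined near $[-T,T]$ and $x(0)=0$. Then*

$$\big[\Phi-\tfrac12H+\tfrac{15}4(p-x)^2\big](T)+\tfrac1{20}I(-T,T)\le\tfrac45\big[\Phi-\tfrac{12}5(xp+z^2)\big](-T).$$

*Proof.* **Step 1: the weight.** For $0\le t\le T$ and $s=e^{-t}$, put

$$W(t)=1+s-s^2,\qquad W(-t)=1/W(t).$$

Then $W\in C^{1,1}$ increases from $\frac45$ to $\frac54$. The function $\sigma=W'/W$ is even, with $\sigma(0)=1$ and $\sigma(\pm T)=0$. On $[0,T]$ we have $W''+3W'+2W=2$, so

$$3\sigma+\sigma^2\le-\sigma'\le3\sigma+\sigma^2+\tfrac25.\tag{4.1}$$

In particular $0\le\sigma\le1$. Put $\kappa=\sigma+\sigma^2/4\in[0,\frac54]$.

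Expand $u$ in an orthonormal basis of spherical harmonics. By (2.1), (2.2) and one integration by parts, $\frac45\Phi(-T)-\frac54\Phi(T)$ is the sum of $\int_{-T}^T\mathcal Q_\lambda[\varphi]\,dt$ over the coefficients $\varphi$. Here $\lambda$ is the corresponding eigenvalue of $\Lambda$, and

$$\begin{aligned}
\mathcal Q_\lambda[\varphi]={}&W\varphi''^2+(W''+4W')\varphi\varphi''+\big((2\lambda-1)W-W''-2W'\big)\varphi'^2\\
&+(2\lambda-1)W'\varphi\varphi'+\big(\lambda(\lambda+2)W-(3+2\lambda)W'\big)\varphi^2.
\end{aligned}$$

Substituting $f=W^{1/2}\varphi$ gives

$$\mathcal Q_\lambda[\varphi]=\mathcal J[f]+\lambda\big(2f'^2+(\lambda+2-2\kappa)f^2\big)+\Theta',\tag{4.2}$$

where

$$\begin{aligned}
\mathcal J[f]&=f''^2+4\kappa ff''-(1+2\kappa)f'^2+(\kappa^2-3\kappa-\tfrac14\sigma'^2)f^2,\\
\Theta&=-\sigma f'^2+\tfrac12\sigma^2ff'-(\sigma^2+\tfrac14\sigma^3)f^2.
\end{aligned}$$

The term $\Theta'$ integrates to zero over $[-T,T]$. The other terms in (4.2) are invariant under reflection, so it suffices to estimate them on $[0,T]$.

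**Step 2: nonconstant harmonics.** For $\lambda\ge\frac74$, these terms are at least

$$\tfrac52(1-\sigma)f'^2+(\mathcal V+\tfrac1{16})f^2,\qquad\mathcal V=\tfrac{13}2-\tfrac{13}2\kappa-3\kappa^2-\tfrac14\sigma'^2.$$

Put $w=1-\sigma$ and $\rho=3w(1-w^2)$. Then $\rho(0)=\rho(T)=0$, and

$$\frac{\rho^2}{\frac52w}=\tfrac{18}5w(1-w^2)^2\le\frac{288}{125\sqrt5}<1.04.$$

Adding $(\rho f^2)'$ and completing the square gives

$$\int_0^T\big(\tfrac52wf'^2+\mathcal Vf^2\big)\ge\int_0^T(\mathcal V+\rho'-1.04)f^2.$$

With $\tau=-\sigma'$, the last coefficient is

$$5.46-\tfrac{13}2\kappa-3\kappa^2+(-6+18\sigma-9\sigma^2)\tau-\tfrac14\tau^2.$$

This is concave in $\tau$. At the two endpoints allowed by (4.1) it equals

$$\begin{aligned}
F_0&=5.46-24.5\sigma+41.125\sigma^2-12\sigma^3-9.4375\sigma^4,\\
F_1&=3.02-17.9\sigma+37.325\sigma^2-12\sigma^3-9.4375\sigma^4.
\end{aligned}$$

On $[0,\frac12]$ we have

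$$F_0\ge5.46-24.5\sigma+32.7\sigma^2,\qquad F_1\ge3.02-17.9\sigma+28.9\sigma^2,$$

and both quadratics have negative discriminant. On $[\frac12,1]$, each $F_i'$ is concave and positive at $\frac12$, so $F_i$ attains its minimum at an endpoint. Finally, $F_0(1)=0.6475$ and $F_1(1)=1.0075$.

Thus both polynomials are positive on $[0,1]$. The nonconstant harmonics therefore contribute at least $\frac1{16}\int W|y|^2\ge\frac1{20}I(-T,T)$.

**Step 3: the mean.** We claim that every $f\in H^2(0,T)$ with $f(0)=0$ satisfies

$$J(f):=\int_0^T\mathcal J[f]+\tfrac{12}5f(T)f'(T)\ge\tfrac{12}5\big(f'(T)-f(T)\big)^2.\tag{4.3}$$

By (4.2), with $f=W^{1/2}\varphi$,

$$J(f)=\int_0^T\mathcal Q_0[\varphi]-\varphi'(0)^2+3\varphi(T)\varphi'(T).$$

The first variation of $\mathcal Q_0$ at $\varphi_*=1-s$ in a direction $\eta$ is the total derivative

$$\big[(-5s+5s^2-2s^3)\eta'+(-6s+7s^2-2s^3)\eta\big]'.$$

If $\eta(0)=0$, its integral is $2\eta'(0)-\frac32(\eta(T)+\eta'(T))$. This cancels the variation of the two boundary terms. Hence $f_*=W^{1/2}\varphi_*$ lies in the kernel of the bilinear form of $J$.

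Since $f_*'(T)=f_*(T)\ne0$, we may subtract a multiple of $f_*$ in (4.3) and assume $f(T)=0$. With $\varepsilon=(T/\pi)^2<0.049$ and norms in $L^2(0,T)$, we then have

$$\|f'\|^2\le\varepsilon\|f''\|^2,\qquad\|f\|\le\varepsilon\|f''\|,\qquad f'(T)^2\le\tfrac T3\|f''\|^2.$$

The last bound follows from $Tf'(T)=\int_0^Ttf''$. By (4.1), $3\kappa-\kappa^2+\frac14\sigma'^2\le8$. Therefore

$$J(f)\ge(1-5\varepsilon-\tfrac72\varepsilon-8\varepsilon^2)\|f''\|^2\ge0.56\|f''\|^2\ge\tfrac{12}5f'(T)^2,$$

which proves (4.3).

**Step 4.** Apply (4.3) to $W^{1/2}x$ and to its reflection. Together with Step 2, this gives

$$\big[\tfrac54\Phi-3xp+3(p-x)^2\big](T)+\tfrac1{20}I(-T,T)\le\tfrac45\big[\Phi-\tfrac{12}5(xp+z^2)\big](-T).$$

Finally, use $\frac14\Phi\ge\frac34z^2-\frac12H$ from Lemma 1, and $\frac34z^2-3xp=\frac34(p-x)^2$. ∎

## 5. A monotone quantity

For $s\ge0$ define

$$h(s)=\int_s^\infty\min\{\tfrac12r,\ 3(1-r)_+\}\,dr.$$

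This function is nonincreasing, vanishes for $s\ge1$, and satisfies $h(s)\le\frac32(1-s)^2$. The function $h(s)+s^2/4$ is convex and nondecreasing, and equals $\frac3{14}$ on $[0,\frac67]$. Moreover,

$$h(B)-h(A)\ge\tfrac3{14}(A-B)^2\qquad(0\le B\le A\le1).\tag{5.1}$$

Indeed, $[B,A]$ is the image of $[0,1]$ under a homothety of ratio $A-B$ with centre in $[0,1]$. The integrand defining $h$ is concave and nonnegative on $[0,1]$, so its integral over $[B,A]$ is at least $(A-B)^2h(0)$.

**Lemma 6.** *Let $a<b$ be critical, with $p\ne0$ on $(a,b)$. Put $A=|x(a)|$ and $B=|x(b)|$. If $\Phi(a)<3+h(A)$, then*

$$\Sigma:=\Phi(b)+\tfrac1{20}I(a,b)\le3+h(B).$$

*Proof.* Since $3A^2\le\Phi(a)$, we have $A\le1$. We repeatedly combine (2.3) with Lemma 2 for $q=|p|$, and replace $u$ by $-u$ when convenient. On an infinite interval, $p$ is bounded and integrable, and $p'\in L^2$ by (2.3). So Lemma 2 still applies, and Lemma 3 applies by passing to the limit.

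*Case 1: $|x|$ decreases throughout.* By Lemma 2(2) and (5.1),

$$\Sigma\le3+h(A)+\tfrac3{14}(A-B)^2\le3+h(B).$$

*Case 2: $|x|$ increases throughout.* By Lemma 3 with $v_0=0$ and $\beta=\frac14$,

$$\Sigma+\tfrac14B^2\le3+h(A)+\tfrac14A^2\le3+h(B)+\tfrac14B^2.$$

In the remaining cases $x$ has a zero in $(a,b)$, which we translate to $0$.

*Case 3: $b\le T$.* Apply Lemma 2(2) on $(a,0)$, and Lemma 2(3), with time reversed, on $(0,b)$. The terms $p(0)^2$ cancel. By (5.1),

$$\Sigma\le3+h(A)+\tfrac3{14}A^2-\tfrac14B^2\le3+h(0)-\tfrac14B^2\le3+h(B).$$

*Case 4: $a\ge-T$.* Apply Lemma 2(3) on $(a,0)$, and Lemma 3 with $v_0=0$, $\beta=\frac14$ on $(0,b)$. This gives

$$\Sigma+\tfrac14B^2\le\Phi(a)-p(0)^2+\tfrac78p(0)^2\le3+h(0),$$

and we conclude as in Case 3.

*Case 5: $a<-T$ and $b>T$.* Assume $x>0$ on $(a,0)$. We first show that (3.1) holds with $t_1=-T$.

If $x_1:=x(-T)\ge\frac37$, this is Lemma 4. If $x_1<\frac37$, use Lemma 2(1) and the inequality $-\frac{12}5(xp+z^2)\le3x^2$. They bound the left side of (3.1) by

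$$3+h(A)+\tfrac12(A-x_1)^2+3x_1^2.$$

This is convex in $A\in[x_1,1]$. Its endpoint values are

$$3+\tfrac3{14}+\tfrac{11}4x_1^2\qquad\text{and}\qquad3+\tfrac12(1-x_1)^2+3x_1^2,$$

and both are less than $\frac{15}4$ for $0\le x_1\le\frac37$.

Now (3.1) and Lemma 5 give

$$\big[\Phi-\tfrac12H+\tfrac{15}4(p-x)^2\big](T)+\tfrac1{20}I(a,T)\le3.$$

Change the sign of $u$, and apply Lemma 3 on $(T,b)$ with $v_0=\frac12$ and $\beta=0$. Since $\frac25(p/2-x)_+^2\le\frac1{10}(p-x)^2$, we obtain $\Sigma\le3$. ∎

Define

$$F(M,x)=3M+M\,h(|x|/\sqrt M)\quad(M>0),\qquad F(M,x)=3M\quad(M\le0).$$

Then $3\le\partial_MF\le4$ and $|\partial_xF|\le|x|/2$. So the equation $F(M(t),x(t))=\Phi(t)$ defines a locally absolutely continuous function $M(t)$. At critical points, $\Phi\ge3x^2$ implies

$$x^2\le M,\qquad3M\le\Phi\le4M.\tag{5.2}$$

**Proposition 7.** *If $a<b$ are critical, then $M(b)+\frac1{80}I(a,b)\le M(a)$.*

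*Proof.* Suppose first that $p\ne0$ on $(a,b)$. Apply Lemma 6 to $u/\sqrt{M_0}$, where $M_0>M(a)$. This gives

$$\Phi(b)+\tfrac1{20}I(a,b)\le F(M_0,x(b)).$$

Let $M_0\downarrow M(a)$ and use the bounds on $\partial_MF$.

Almost everywhere on $\{p=0\}$ we have $x'=0$ and $\Phi'\le-\frac1{16}|y|^2$, so $M'\le-\frac1{64}|y|^2$. In general, integrate $M'$ over this set and over the components of its complement. Infinite endpoints that are limits of critical points are handled by continuity. ∎

## 6. Proofs of the theorems

### Proof of Theorem A

Suppose $u$ is admissible in $\mathbb R^8$ and smooth near a point $P_0$. Suppose also that it is smooth near infinity, with $\nabla^k(u-1)=O(|P|^{-4-k})$ for all $k$.

In coordinates centred at $P_0$, both infinite endpoints are critical. Indeed, $(x,p,\Phi)$ tends to $(1,0,3)$ at $-\infty$ and to $(u(P_0),0,3u(P_0)^2)$ at $+\infty$. Proposition 7 and (5.2) give

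$$|u(P_0)|\le1.\tag{6.1}$$

For the Green function, translate $Q$ to $0$, extend $G_\Omega(\cdot,0)$ by zero, and take the Kelvin transform

$$u(P)=16\pi^4|P|^{-4}G_\Omega(P/|P|^2,0).$$

It vanishes near $0$, because $\Omega$ is bounded. It has the required behaviour at infinity, because $G_\Omega(\cdot,0)-\Gamma$ is smooth near $0$.

For $\chi\in C_c^\infty(\mathbb R^8\setminus\{0\})$, the product $\chi G_\Omega(\cdot,0)$ lies in $H_0^2(\Omega\setminus\{0\})$. It is therefore orthogonal to $G_\Omega(\cdot,0)$ in the form $\int\Delta\cdot\,\Delta\cdot$. The Kelvin transform preserves this form, so $u$ is admissible. Now (6.1) is exactly $|G_\Omega|\le\Gamma$.

It follows that $0\le\Gamma-G_\Omega\le2\Gamma$. This proves the bound on the regular part when $|P-Q|\ge\frac14\max\{d(P),d(Q)\}$.

Otherwise, by symmetry, assume $d(Q)\ge d(P)$. The function $w=\Gamma(\cdot-Q)-G_\Omega(\cdot,Q)$ is biharmonic in $B(Q,d(Q))$, and is $O(d(Q)^{-4})$ outside $B(Q,d(Q)/2)$. Write $\chi w=\Gamma*\Delta^2(\chi w)$, with a cutoff $\chi$ that varies only in the middle of this shell. Interior estimates in the shell then give $|w(P)|\le Cd(Q)^{-4}$.

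The bound $|u|\le\Gamma*|f|$ follows from the representation formula.

Finally, $U_K$ minimizes $\int|\Delta U|^2$ in the closure of the test functions equal to $1$ near $K$. Hence $\chi(1-U_K)\in H_0^2(\mathbb R^8\setminus K)$ for every test function $\chi$, and $1-U_K$ is admissible. The required decay follows from $U_K=\Gamma*\Delta^2U_K$. By (6.1), $|1-U_K|\le1$ off $K$. ∎

### Proof of Theorem B

Put $\mathcal K=|\Phi|+x^2+p^2$. We claim that, for all finite $t_0<t_1$,

$$\mathcal K(t_1)+I(t_0,t_1)\le C\mathcal K(t_0).\tag{6.2}$$

There are three basic cases.

* If $p\ne0$ and $|x|$ decreases on $(t_0,t_1)$, extend $|p|$ linearly to zero on $[t_0-1,t_0]$, unless $p(t_0)=0$. Lemma 2(1) and (2.3) give $\Phi(t_1)+\frac1{16}I(t_0,t_1)\le C\mathcal K(t_0)$. Now use $\Phi\ge\frac12p^2-15x^2$, which follows from Lemma 1.
* If $p\ne0$ and $|x|$ increases, use Lemma 3 with $v_0=\beta=0$, together with $\Phi\ge p^2+3x^2$.
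* If both endpoints are critical, use Proposition 7 and (5.2).

Splitting an arbitrary interval at its first and last critical points, and then at zeros of $x$ outside them, gives at most five intervals of these types. This proves (6.2).

For a local solution in $B_1$, equations (2.1), (2.2) and the Caccioppoli inequality give

$$\mathcal K(2)\le C\|u\|^2_{H^2(B_{1/2})}\le C\int_{B_1}u^2.$$

Here (2.1) bounds a weighted average of $\Phi$ near $t=2$, and (2.2) bounds its variation. Therefore

$$\sup_{t\ge2}x(t)^2+I(2,\infty)\le C\int_{B_1}u^2.\tag{6.3}$$

Rescaling (6.3) and centring it at each Lebesgue point proves the first assertion.

Now let $\Omega$ be Lipschitz, centre the coordinates on $\partial\Omega$, and rescale so that $r_0=1$. The complement of $\Omega$ occupies a fixed fraction of every sphere under consideration. Hence $|u(t)|^2\le C|y(t)|^2$.

Put $j(t)=\int_t^\infty|u(s)|^2ds$. By (6.3), $j(2)\le C\int_{B_1}u^2$. By its rescaled version, for $t,\ell\ge2$,

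$$j(t+\ell)\le C\int_t^\infty e^{-4(s-t)}|u(s)|^2ds\le C\big(j(t)-j(t+\ell)\big)+Ce^{-4\ell}j(t+\ell).$$

For a large fixed $\ell$, this gives $j(t+\ell)\le\vartheta j(t)$ with $\vartheta<1$. Consequently

$$\int_{B_r}u^2\le Cr^{8+2\alpha}\int_{B_1}u^2$$

for some $\alpha\in(0,1)$. The Caccioppoli and Poincaré inequalities now give (1.2). ∎

### A consequence for Lipschitz domains

Let $\Omega\subset\mathbb R^n$, $n\ge4$, be a bounded Lipschitz domain with connected boundary. Shen [7, Theorem 1.10] considers biharmonic functions whose gradient has nontangential maximal function in $L^2$ and whose Dirichlet data vanish on $B_{r_0}\cap\partial\Omega$. He proves that if they satisfy (1.2) with an exponent $\lambda$ in place of $6+2\alpha$, then the $L^p$ Dirichlet problem is uniquely solvable for $2<p<2+4/(n-\lambda)$.

These functions are local solutions by the $L^2$ regularity theory [10]. Theorem B therefore gives unique solvability in $\mathbb R^8$ for

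$$2<p<4+\varepsilon(\Omega).$$

The range obtained in [8] ends near $3.7$. The exponent $4$ cannot be increased for general Lipschitz domains [9].
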